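# Rayleigh–Taylor breakdown and curvature blow-up for Muskat graphs with viscosity contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-phase Muskat problem with the denser fluid below and any Atwood number $0<|A|<1$. We construct solutions that start Rayleigh–Taylor stable and lose stability in finite time while remaining analytic graphs. This answers a question of Matioc. We then construct stable analytic graphs whose curvature blows up in finite time with bounded slope. Finally, in every dimension, we show that the Rayleigh–Taylor condition can fail for graphs that are arbitrarily small in the Lipschitz and critical Sobolev norms. This answers a question of Matioc and Prokert.

## 1. Introduction

Two fluids with viscosities $\mu_\pm$ and densities $\rho_+<\rho_-$ obey Darcy's law in $\Omega_\pm=\{\pm(y-f(t,x))>0\}$. There is no surface tension, and $x\in\mathbb X$, where $\mathbb X=\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. Put $A=(\mu_--\mu_+)/(\mu_-+\mu_+)$ and $z=x+if$. Define real operators $\mathbb A=\mathbb A(f)$ and $\mathbb B=\mathbb B(f)$ by
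$$\mathbb B+i\mathbb A=z'C_z,\qquad C_zw(x)=\frac1\pi\,\mathrm{pv}\!\int_{\mathbb R}\frac{w(s)\,ds}{z(x)-z(s)}.$$
On $\mathbb T$ the kernel of $C_z$ is $\frac1{2\pi}\cot\frac{z(x)-z(s)}2$. After rescaling time, the Muskat problem is [M1, M2, AMW]
$$f_t=F(f):=\mathbb B\omega,\qquad (1+A\mathbb A)\omega=-f'. \tag{1}$$
The Rayleigh–Taylor (RT) condition is
$$\sigma[f]:=1+AF(f)>0 .$$

### Known results

Escher, Matioc and Walker [EMW] showed that the RT condition identifies a domain of parabolicity, in which the problem is solved by maximal regularity. Local well-posedness under this condition is known in $H^3$ [CCG], in $H^2$ [M1, M2], in all subcritical $H^s$ [NP, MP], and in the critical spaces $B^{1+1/p}_{p,1}$ [AMW]. Small data in the Wiener algebra [GGPS] or in $\dot B^1_{\infty,1}$ [N] give global solutions.

For $A=0$, and for the one-phase problem, every smooth graph satisfies the RT condition. For $A=0$ there are global solutions when the slope is below one [Ca] or the $H^{3/2}$ norm is small [CL, AN]. In the one-phase case there are global solutions for all periodic Lipschitz data [DGN].

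For $A=0$, the RT condition can be lost when the interface turns over [CCFGL], and smoothness can be lost afterwards [CCFG]. In these examples the slope blows up first. Two-phase singularities are also known when the flat state is itself unstable [SCH], and in the presence of a rigid bottom [Z].

For $A\ne0$, two questions about the domain of parabolicity have been posed as open.

1. Can a solution that stays bounded in $H^2(\mathbb R)$ violate the RT condition in finite time? (Matioc [M1, after Theorem 1.2].)
2. Does $\rho_->\rho_+$ imply the RT condition for every graph? (Matioc and Prokert [MP, §1].)

### New results

Throughout, $0<|A|<1$ is arbitrary.

**Theorem 1.** Let $\mathbb X=\mathbb R$ or $\mathbb T$. There is a real-analytic solution of (1) on some interval $[-t_0,t_0]$, bounded in every $H^k(\mathbb X)$, such that $\inf_x\sigma$ is positive for $t<0$, zero for $t=0$, and negative for $t>0$.

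**Theorem 2.** Let $0<\alpha<1$. There are a real-analytic $f_0$ on $\mathbb T$ with $\sigma[f_0]>0$, a time $T_*<\infty$, and a real-analytic solution $f$ on $[0,T_*)$ with the following properties. It is the only $C^\infty$ solution with datum $f_0$, it is bounded in $C^{1+\alpha}$, and
$$\|f(t)\|_{C^{1+\beta}}\to\infty\quad\text{as }t\uparrow T_*,\qquad\text{for every }\beta>\alpha .$$
In particular, the curvature blows up while the slope stays bounded.

**Theorem 3.** Let $N\ge1$, $1\le p\le\infty$ and $1<q\le\infty$.

(a) There are $f_0\in C_c^\infty(\mathbb R^N)$, arbitrarily small in $W^{1,\infty}\cap B^{1+N/p}_{p,q}$, for which the RT inequality is strictly reversed at some point. The same holds on $\mathbb T$.

(b) On $\mathbb R$ and on $\mathbb T$, these data can be chosen so that (1) has no solution in $C([0,T];H^3)$ for any $T>0$.

(c) On $\mathbb T$ there are arbitrarily small analytic data with an analytic solution whose curvature blows up in arbitrarily short time.

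The case $p=q=2$ is $H^{1+N/2}$. So the small-data global regularity theorems for $A=0$ do not extend to any $0<|A|<1$. Also, the summability index $1$ in [N] cannot be raised while preserving smooth solutions.

The data in Theorems 1 and 2 have large slope, and the singularity in Theorem 2 forms after stability is lost. We do not decide whether stable data of small slope can break down.

The idea taken from [EMW] is that the RT function is the dissipative coefficient of the linearization, so that its sign yields maximal regularity. We first show that this sign can change along the flow. We then use the resulting local backward parabolicity to create a singularity. For this we prove Hölder maximal regularity on moving complex domains, a type of domain used for $A=0$ in [CCFG].

## 2. Preliminaries

The symmetry $(f,A)\mapsto(-f,-A)$ preserves (1) and $\sigma$, so assume $0<A<1$. Let $H$ be the Hilbert transform and $\Lambda=H\partial_x$. Put
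$$J=1+f'^2,\qquad \kappa=1\pm A\ \text{ in }\Omega_\pm,\qquad \dot\sigma[f]=A\,dF(f)[F(f)].$$
Along solutions, $\dot\sigma=\sigma_t$.

We use these facts from [M1, M2]. For $f\in H^2(\mathbb X)$, the operators $1\pm A\mathbb A$ are invertible on $L^2$ and $H^1$, and $F:H^2\to H^1$ is real-analytic. On $\mathbb R$, the Rellich identity bounds the inverses on $L^2$ in terms of $A$ and $\|f'\|_\infty$. On $\mathbb T$, $\mathbb Aw$ always has mean zero, and hence so does $\omega$. Since $F$ commutes with translations, it is also analytic from $H^{k+1}$ to $H^k$ for $k\ge1$.

### The transmission problem

By the Plemelj formulas, $\omega$ and $\sigma$ are characterized as follows. There are holomorphic functions $G_\pm$ in $\Omega_\pm$, tending to $-i$ at infinity, with boundary values
$$G_\pm z'=-(1\pm A)\omega-i\sigma . \tag{2}$$
The fluid velocity is $(\overline{G_\pm}-i)/A$.

Write $G=-\Psi_y-i\Psi_x=\kappa(P_x-iP_y)$. Then (2) says that $\Psi$ and $P$ are continuous weak solutions of
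$$\operatorname{div}(\kappa^{-1}\nabla\Psi)=0,\qquad \operatorname{div}(\kappa\nabla P)=0. \tag{3}$$
Let $\tau=\tau_1+i\tau_2$ be the unit tangent, $n=i\tau$ the normal, and $s$ the arclength. Then
$$G_\pm\tau=(1\pm A)W-iV,\qquad W=\partial_sP,\qquad V=\partial_s\Psi=\kappa\partial_nP=\sigma/\sqrt J . \tag{4}$$
The interface moves with normal velocity $(V-\tau_1)/A$.

### Linearization

On $\mathbb T$, define real operators $S,D$ by $(S+iD)w=C_z(z'w)$. Then $\mathbb B\partial_x=\partial_xS$, $\mathbb A\partial_x=\partial_xD$ and $D=-\mathbb A^*$.

**Lemma 4.** For smooth periodic $f$ we have $dF(f)h=\partial_x\mathcal L(f)h$, where
$$\mathcal L(f)h=S(1+AD)^{-1}\Big(-\frac{\sigma h}J+AS\frac{\omega h}J\Big)+D\frac{\omega h}J+\frac{(\omega+\sigma f')h}{AJ}.$$
Consequently
$$dF(f)h=-\Lambda(ah)+(bh)'+Kh,\qquad a=\frac\sigma J,\quad b=\frac{(1-A^2)\omega+\sigma f'}{AJ}. \tag{5}$$
The operator $K$ has a smooth kernel, which is analytic if $f$ is.

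*Proof.* The variation of $G_\pm z'$ is $(\delta G_\pm)z'+(ihG_\pm)'$. Put
$$\nu=\delta\omega-(\omega f'h/J)',\qquad m=(\omega h/J)',\qquad \psi=\delta\sigma-((\omega+\sigma f')h/J)'.$$
Then (2) gives
$$(\delta G_\pm)z'=-\nu-(\sigma h/J)'-i\psi\mp A(\nu-im).$$
Since $\delta G_\pm$ vanish at infinity, the Plemelj formulas say that the average of these two values is $A(\mathbb A-i\mathbb B)(\nu-im)$. Thus
$$(1+A\mathbb A)\nu=-(\sigma h/J)'+A\mathbb Bm,\qquad \psi=A(\mathbb B\nu+\mathbb Am).$$
As $\delta\sigma=A\,dF(f)h$, this is the first formula. Formula (5) follows because $S-H$, $D$ and $H^2+1$ have smooth (respectively analytic) kernels. ∎

### Analytic solutions

Let $X^k_\rho$ be the space of $u$ for which $\zeta\mapsto u(\cdot+\zeta)$ is a bounded holomorphic map from $\{|\operatorname{Im}\zeta|<\rho\}$ to $H^k(\mathbb X)$.

**Lemma 5.** Every real $f_0\in X^2_\rho$ generates a solution that is analytic in $t$ near $0$, with values in some $X^2_{\rho'}$. It is locally unique among solutions continuous in such a space.

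*Proof.* The map $F$ has a bounded holomorphic extension to a fixed complex $H^2$-neighbourhood of the real translates of $f_0$. The extension commutes with translations. So, for all small $\rho$, it is uniformly Lipschitz from a fixed ball about $f_0$ in $X^2_\rho$ to $X^1_\rho$. The inclusion $X^1_\rho\subset X^2_{\rho'}$ has norm at most $C/(\rho-\rho')$. These are the hypotheses of the abstract Cauchy–Kovalevskaya theorem [Ni]. ∎

## 3. A path out of the domain of parabolicity

**Proposition 6.** There is a smooth path $(g_\lambda)_{0\le\lambda\le1}$ in $C^\infty(\mathbb T)$ with $g_0=0$ such that

1. $\min\sigma[g_1]<0$;
2. $\dot\sigma[g_\lambda](x)<0$ whenever $\sigma[g_\lambda](x)=\partial_x\sigma[g_\lambda](x)=0$.

By scaling, we may work with period $4\pi$. We perturb a row of long fingers so that neighbouring fingers are deformed differently.

### Step 1. Long fingers

Let $\sinh f=M\sin x$. A direct computation shows that
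$$G_\pm(\zeta)=-i\pm\frac{AMe^{\pm i\zeta}}{1+iMe^{\pm i\zeta}} \tag{6}$$
satisfy (2) with $\omega=-f'$ and $\sigma=1-A\tanh f>0$. The denominators have no zeros in $\overline{\Omega_\pm}$, and have modulus at least $1/2$ there. Hence $F(f)=-\tanh f$, and $M(t)=Me^{-t}$ gives an exact solution. This is the solution of Jacquard and Séguier [JS].

Put $\varepsilon=1/M$ and $\Gamma_\varepsilon=\{\sin x=\varepsilon\sinh y\}$. A superscript $0$ refers to this curve. On it,
$$\tau_1^0=\frac{\varepsilon\cosh y}{\sqrt{1+\varepsilon^2}},\qquad V^0=\frac{\varepsilon\,v(y)}{\sqrt{1+\varepsilon^2}},\qquad v(y):=\cosh y-A\sinh y. \tag{7}$$

The function $\sin x-\varepsilon\sinh y$ has gradient of length $\sqrt{1+\varepsilon^2}$ on $\Gamma_\varepsilon$, and uniformly bounded derivatives nearby. So the curves $\Gamma_\varepsilon$ have uniformly smooth tubular neighbourhoods of fixed width. As $\varepsilon\to0$ they converge locally smoothly to the lines $L_j=\{x=j\pi\}$, $j=0,1,2,3$. The line $L_j$ is oriented upward for even $j$ and downward for odd $j$. In the limit, $\kappa=1-A$ on $(0,\pi)\cup(2\pi,3\pi)$.

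By (6), $\nabla\Psi^0$ and $\partial_t\nabla\Psi^0$ are uniformly bounded in each phase, together with all derivatives. On bounded sets,
$$\nabla\Psi^0=(\kappa,0)+O(\varepsilon),\qquad \partial_t\nabla\Psi^0=O(\varepsilon).$$

### Step 2. The linear problem on four lines

Pulling back by a diffeomorphism $\mathrm{id}+Y$ turns the equation for $\Psi$ into
$$\operatorname{div}(\kappa^{-1}E(\nabla Y)\nabla\Psi)=0,\qquad E(B)=\det(I+B)(I+B)^{-1}(I+B)^{-T}.$$
Linearize at the four lines, where $\nabla\Psi=(\kappa,0)$, in a direction $X=(X_1,X_2)$. Since $E'(0)B=(\operatorname{tr}B)I-B-B^T$, the variation $u$ of $\Psi$ solves
$$\operatorname{div}(\kappa^{-1}\nabla u-\nabla X_1)=0,\qquad \nabla u\in L^2. \tag{8}$$
This determines $u$ up to a constant.

Let $(e_0,\dots,e_3)=(1,1,-1,-1)$, and suppose $X_1=e_j\varphi(y)$ on $L_j$, with $\varphi$ a Schwartz function. We seek $u$ with $u=e_jp(y)$ on $L_j$. Equation (8) says that $u/\kappa-X_1$ is harmonic in each strip and that its $x$-derivative is continuous across the lines. After Fourier transformation in $y$, all four matching conditions read
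$$\tanh\frac{\pi\xi}2\Big(\frac{\hat p}{1-A}-\hat\varphi\Big)=-\coth\frac{\pi\xi}2\Big(\frac{\hat p}{1+A}-\hat\varphi\Big).$$
This is $(1-A\operatorname{sech}\pi\xi)\hat p=(1-A^2)\hat\varphi$. Define $\gamma\in(0,\frac12)$ by $\cos\pi\gamma=A$. Inverting the Fourier transforms gives
$$(1-A^2)\varphi=p-Ak_0*p,\qquad p=\mathcal P\varphi:=(1-A^2)(\varphi+k*\varphi), \tag{9}$$
where
$$k_0(y)=\frac1{2\pi\cosh(y/2)},\qquad k(y)=\frac{A}{\pi\sqrt{1-A^2}}\,\frac{\sinh((1-\gamma)y)}{\sinh y}.$$
The construction rests on the fact that $k$ decays more slowly than $k_0$.

### Step 3. Justifying the linearization

Fix $\varphi$, and let $p=\mathcal P\varphi$. Let $X=(e(x)\varphi(y),0)$, where $e$ is smooth, $4\pi$-periodic and equal to $e_j$ near $j\pi$. For $0\le\lambda\le2$ put
$$\Gamma_{\varepsilon,\lambda}=(\mathrm{id}+\varepsilon\lambda X)\Gamma_\varepsilon .$$
Its stream function is defined by (3) and $\nabla(\Psi-x)\in L^2$. We pull all quantities back by $\mathrm{id}+\varepsilon\lambda X$.

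Extend the pulled-back velocity $A^{-1}(V-\tau_1)n$ constantly along the normals of $\Gamma_\varepsilon$, and cut it off at a fixed distance. Call this vector field $Z$. A dot denotes the derivative at $t=0$ along the curves $(\mathrm{id}+\varepsilon\lambda X+tZ)\Gamma_\varepsilon$.

**Lemma 7.** On all of $\Gamma_\varepsilon$ we have $\tau_1=\tau_1^0+O(\varepsilon)$ and $V=V^0+O(\varepsilon)$. On bounded parts of the branch near $L_j$, uniformly in $\lambda$,
$$\varepsilon^{-1}(\tau_1,V,\dot V)\to(\cosh y,v,v)+(-1)^je_j\lambda\,(\varphi',p',w), \tag{10}$$
where
$$w=Ap''-\frac{1-A^2}A\,k''*p .$$

*Proof.* Let $\mathcal H^m$ be the space of functions that are $H^m$ on each side of $\Gamma_\varepsilon$. Write $E=E(\varepsilon\lambda\nabla X)$. A finite-energy solution of $\operatorname{div}(\kappa^{-1}(E\nabla u+g))=0$ satisfies
$$\|\nabla u\|_{\mathcal H^m}\le C_m\|g\|_{\mathcal H^m}, \tag{11}$$
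with $C_m$ independent of small $\varepsilon$. For $m=0$ this is the energy estimate. For $m>0$, sum the usual local estimates for transmission problems over a cover by balls of fixed size. These are uniform by Step 1.

The function $u=(\Psi-\Psi^0)/\varepsilon$ solves such an equation with $g=\varepsilon^{-1}(E-I)\nabla\Psi^0$, which is bounded in every $\mathcal H^m$. Hence $V-V^0=O(\varepsilon)$ in every $H^m(\Gamma_\varepsilon)$. The same is clear for $\tau-\tau^0$.

Normalize $u$ by adding a constant. By (11), any sequence $\varepsilon\to0$, with $\lambda$ convergent, has a subsequence along which $u$ converges locally and piecewise smoothly. The limit has finite energy and solves (8) for $\lambda X$. So it equals $\lambda e_jp$ on $L_j$, up to a constant. This gives the limit of $V/\varepsilon$. The limit of $\tau_1/\varepsilon$ is immediate.

It follows that $Z=Z^0+\varepsilon Z^1$, with $Z^1$ bounded in every $H^m$. Locally, $Z^1$ converges to a field whose value on $L_j$ is
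$$\big(\lambda e_jA^{-1}(\varphi'-p'),\,0\big).$$
By Step 1, both $Z^0$ and $\nabla\dot\Psi^0=\nabla(\partial_t\Psi^0+Z^0\cdot\nabla\Psi^0)$ are piecewise bounded with all derivatives, and are $O(\varepsilon)$ on bounded sets.

Differentiate the equation for $\Psi$ in $t$, and subtract the same equation for $\lambda=0$. Then $\dot u=(\dot\Psi-\dot\Psi^0)/\varepsilon$ solves an equation of the form above, with
$$g=E'(\varepsilon\lambda\nabla X)[\nabla Z^1]\nabla\Psi+\frac{E-I}\varepsilon\nabla\dot\Psi^0+\frac{E'(\varepsilon\lambda\nabla X)[\nabla Z^0]\nabla\Psi-E'(0)[\nabla Z^0]\nabla\Psi^0}\varepsilon .$$
All three terms are bounded in $\mathcal H^m$, and the last two tend to zero locally. The same compactness argument shows that, up to a constant, $\dot u\to\lambda e_jA^{-1}\mathcal P(\varphi'-p')$ on $L_j$. By (9), the derivative of $A^{-1}\mathcal P(\varphi'-p')$ is $w$.

On bounded sets $V$ and $Z$ are $O(\varepsilon)$, so $\dot V=\dot V^0+\varepsilon\partial_s\dot u+O(\varepsilon^2)$. Finally $\dot V^0/\varepsilon\to v$ by (7), since $\varepsilon(t)=\varepsilon e^t$ along the exact solution. ∎

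### Step 4. Choosing the perturbation

Fix a compact interval $I\subset\{\tanh y>A\}$. On it, $v<(1-A^2)\cosh y$. Choose a smooth $p_1$ supported in the interior of $I$ with
$$\min(p_1'/v)=-1,\qquad \max(p_1'/v)\le\tfrac12 .$$
A short descent followed by a slow ascent achieves this with $\|p_1\|_\infty$ as small as we like. By the first formula in (9), we may therefore assume that $\varphi_1=\mathcal P^{-1}p_1$ satisfies $|\varphi_1'|\le\theta\cosh y$ for some $\theta<1$. Fix $1<\lambda_1<\min(2,1/\theta)$.

Next fix $\beta\in(\gamma,\frac12)$ and a nonzero $\chi\in C_c^\infty$ with $\chi\ge0$. Put
$$p_2(y)=e^{\beta R}\chi(y-R),\qquad \varphi_2=\mathcal P^{-1}p_2 .$$
By (9),
$$\sup_y\frac{|p_2'|+|\varphi_2'|}{\cosh y}\le Ce^{(\beta-1/2)R}.$$
On the other hand, $k''(y)\sim ce^{-\gamma|y|}$ at infinity with $c>0$. So for large $R$,
$$k''*p_2\ge c'e^{(\beta-\gamma)R}\quad\text{on }I.$$

Let $p=p_1+p_2$ and $\varphi=\varphi_1+\varphi_2$, with $R$ large. For $0\le\lambda\le\lambda_1$ we then have:

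- $\cosh y\pm\lambda\varphi'>0$ everywhere;
- $v\pm\lambda p'>0$, unless the sign is $+$, $y\in\operatorname{supp}p_1$ and $\lambda\ge1$;
- $v+\lambda w<0$ on $I$ for $\lambda\ge\frac12$;
- $v+\lambda_1p'<0$ somewhere.

By (7) and the global $O(\varepsilon)$ bounds, $\tau_1$ and $V$ are positive for $|y|\ge R'$, with $R'$ independent of $\varepsilon$. For $|y|\le R'$ we use (10). Thus, for a fixed small $\varepsilon$, every $\Gamma_{\varepsilon,\lambda}$ with $\lambda\le\lambda_1$ is a graph, and $\dot V<0$ at every zero of $V$. Moreover $\min V<0$ for $\lambda=\lambda_1$.

At a point where $\sigma=\sigma_x=0$, we have $\dot V=\dot\sigma/\sqrt J$ in any parametrization. Now follow the graphs of Step 1 from $M=0$ to $M=1/\varepsilon$, and then the graphs $\Gamma_{\varepsilon,\lambda}$. A smooth reparametrization of this path proves Proposition 6. ∎

## 4. Proof of Theorem 1

We first transfer the path to the line. A *profile* is a smooth function $U(\xi,x)$, periodic in $x$ and compactly supported in $\xi$. Put $U^\delta(x)=U(\delta x,x)$. Write $u_\delta\approx U$ if $u_\delta-U^\delta\to0$ in every $H^m(\mathbb R)$ as $\delta\to0$. Periodic operators act on profiles with $\xi$ frozen.

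**Lemma 8.** If $\Phi$ is a profile and $f=\Phi^\delta$, then $F(f)\approx F(\Phi)$ and $\dot\sigma[f]\approx\dot\sigma[\Phi]$. This holds uniformly for smooth compact families of profiles with a common support.

*Proof.* Let $\Delta_sf=(f(x)-f(x-s))/s$, and let $h\approx\Phi_1$ for a profile $\Phi_1$. Up to factors $f'$ and $h'$, the operators $\mathbb A,\mathbb B$ and their derivatives in the direction $h$ are sums of operators
$$\mathcal Tu(x)=\mathrm{pv}\!\int\mu(\Delta_sf)\,(\Delta_sh)^j\,u(x-s)\,\frac{ds}s,\qquad j\in\{0,1\},$$
with $\mu$ smooth. For an even cutoff $\chi$ equal to $1$ near $0$, the kernel has the form
$$c_0(x)\frac{\chi(s)}s+c_1\frac{1-\chi(s)}s+\ell(x,s).$$
Here $c_1$ is constant, $c_0$ has bounded derivatives, and $|\partial_x^m\ell|\le C_m/(1+s^2)$. So $\mathcal T$ is bounded on every $H^m$, uniformly in $\delta$. The same holds for $(1+A\mathbb A)^{-1}$, by the Rellich bound, the identity $[\partial_x,\mathbb A]=d\mathbb A(f)[f']$, and induction on $m$.

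We claim that if $u\approx U$ and $U$ has mean zero in $x$, then $\mathcal Tu\approx\mathcal TU$. We may replace $u$ by $U^\delta$. We may also replace $h$ by $\Phi_1^\delta$, since for $j=1$ splitting the integral at $|s|=1$ gives
$$\|\mathcal Tu\|_{H^m}\le C\|h\|_{H^{m+2}}\|u\|_{W^{m+1,\infty}} .$$

The kernels $\chi/s$ and $(1-\chi)/s$ define bounded Fourier multipliers that are Lipschitz away from frequency zero. Expand $U=\sum_{n\ne0}U_n(\xi)e^{inx}$. Freezing the multipliers at frequency $n$ gives a total error $O(\delta^{1/2})$ in $H^m$.

In the term with $\ell$, freezing the slow variable changes the integrand by at most $C\min(1,\delta(1+|s|))/(1+s^2)$. The error is therefore $O(\delta|\log\delta|)$ for $|x|\le C/\delta$. For larger $|x|$ it is $O(\delta^{-1}x^{-2})$, by the support of $U^\delta$. The same bounds hold for its derivatives, so it tends to zero in $H^m$. This proves the claim.

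Let $U$ be the periodic density $\omega$ of $\Phi$, which has mean zero. The claim gives $(1+A\mathbb A)U^\delta+f'\to0$ in $H^m$. Hence $\omega\approx U$ and $F(f)\approx F(\Phi)$.

Now take $h=F(f)$ and repeat the argument for
$$(1+A\mathbb A)\dot\omega=-h'-A\,d\mathbb A[h]\omega,\qquad \dot\sigma=A(d\mathbb B[h]\omega+\mathbb B\dot\omega).$$
The periodic $\dot\omega$ also has mean zero, so the claim applies again. ∎

By compactness, the path of Proposition 6 satisfies $\dot\sigma\le-c$ wherever $|\sigma|+|\sigma_x|\le c$, for some $c>0$. So its two properties survive small uniform changes of $\sigma$, $\sigma_x$ and $\dot\sigma$.

On $\mathbb R$, use the path $x\mapsto g_{\lambda\chi(\delta x)}(x)$, where $\chi\in C_c^\infty$, $0\le\chi\le1$ and $\chi(0)=1$. By Lemma 8, it has both properties for small $\delta$. On either $\mathbb R$ or $\mathbb T$, convolution with a narrow Gaussian then gives such a path in $X^2_1$.

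Let $f_*$ be the first member of the path for which $\inf\sigma=0$. On $\mathbb R$ we have $\sigma\to1$ at infinity. So in both cases the zero set of $\sigma[f_*]$ is compact and nonempty. It consists of minima, so $\dot\sigma<0$ on it.

Let $f$ be the solution from Lemma 5 with $f(0)=f_*$. For small $|t|$, we have $\sigma_t<0$ on a neighbourhood of the zero set, and $\sigma\ge c'>0$ outside it. This proves Theorem 1. ∎

For $t<0$ this solution lies in the uniqueness class of [M1, Theorem 1.2]. So it answers Question 1 as posed there.

## 5. Curvature blow-up

**Proposition 9.** Let $f^0$ be a real-analytic periodic solution near $t=0$, with RT function $\sigma^0$. Suppose that at some point $(0,x_0)$ either $\sigma^0<0$, or $\sigma^0=\sigma^0_x=0>\sigma^0_t$. Let $0<\alpha<1$.

For every small $T>0$ there is a point $x_T$ with $\sigma^0(T,x_T)<0$ such that the following holds. For all small $\nu>0$ there is a real-analytic solution $f$ on $[-T/8,T)$ with $\sup_t\|f-f^0\|_{C^{1+\alpha}}=O(\nu)$ and
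$$\lim_{t\uparrow T}f(t,x)=f^0(T,x)+2\nu\operatorname{Re}\big(1-e^{-i(x-x_T)}\big)^{1+\alpha}. \tag{12}$$
As $\nu\to0$, the functions $f,\omega,\sigma,\sigma_t$ and their $x$-derivatives converge to those of $f^0$, uniformly outside any neighbourhood of $(T,x_T)$.

*Proof.* Let $a,b,K$ be as in (5) for $f^0$, and put $c=b-ia$. For small $|t|$, these and all other functions and smooth kernels attached to $f^0$ are holomorphic in a fixed strip $|\operatorname{Im}\zeta|<4\rho$. Write $\zeta=x+iy$. All functions are periodic in $x$.

**Step 1: the domains.** Let $x_t$ solve $\dot x_t=-b(t,x_t)$, starting from $x_0$. Put $d=1-\cos(x-x_t)$. Under either hypothesis there is $\theta>0$ such that, for small $|t|$,
$$a(t,x)\le-\theta t+C(t^2+d),\qquad |\partial_td-b\,\partial_xd|\le Cd .$$
In particular $\sigma^0(T,x_T)<0$. For $-T/8\le t\le T$ define
$$r(t,x)=\frac\theta4(T-t)\Big(t+\frac T2\Big)+L(t+T)d,\qquad \mathcal D_t=\{-\rho-Lt<y<r(t,x)\}.$$
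Then $r>0$ except at $(T,x_T)$.

Consider the flow $\dot\zeta=-c(t,\zeta)$. It satisfies $\dot x=-b(t,x)+O(|y|)$ and $\dot y=a(t,x)+O(|y|)$. On the upper boundary of $\mathcal D_t$,
$$\frac d{dt}(r-y)\ge r_t-br_x-a-Cr\ge\frac{\theta T}{16}-CT^2+(L-C-CLT)d .$$
On the lower boundary, $\frac d{dt}(y+\rho+Lt)\ge L-C$. Fix $L$ large and then $T$ small, so that both expressions are positive and $r+LT\le\rho/4$. From now on, constants may depend on $T$.

Put $\delta(t,\zeta)=\min(r-y,\,y+\rho+Lt)$, which is comparable to the distance to $\partial\mathcal D_t$. Along the flow it increases at a definite rate whenever it is small. So the trajectory $\phi_s$ starting from $\zeta\in\mathcal D_t$ at time $t$ satisfies, for some $c_0>0$,
$$\delta(s,\phi_s)\ge c_0\big(\delta(t,\zeta)+s-t\big),\qquad t\le s\le T. \tag{13}$$

**Step 2: maximal regularity.** Let $\|\cdot\|_{\beta,t}$ be the $C^\beta(\overline{\mathcal D_t})$ norm on holomorphic functions. By the Hardy–Littlewood lemma and Cauchy's estimates, uniformly in $t$,
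$$\|g\|_{\alpha,t}\asymp\sup|g|+\sup\delta^{1-\alpha}|g'|,\qquad |g''|\le C\delta^{\alpha-2}\|g\|_{\alpha,t}.$$
The problem $u_t=(cu)'+g$, $u(T)=u_T$ has the solution
$$u(t,\zeta)=u_T(\phi_T)\,\partial_\zeta\phi_T-\int_t^Tg(s,\phi_s)\,\partial_\zeta\phi_s\,ds .$$
The $\zeta$-derivatives of $\phi_s$ are bounded. Differentiate twice, and use (13) together with $\int_0^\infty(\delta+s)^{\alpha-2}ds=C\delta^{\alpha-1}$. For any splitting $g=g_1+g_2$ this gives
$$\|u(t)\|_{1+\alpha,t}\le C\Big(\|u_T\|_{1+\alpha,T}+\sup_s\|g_1(s)\|_{\alpha,s}+\int_t^T\|g_2(s)\|_{1+\alpha,s}\,ds\Big). \tag{14}$$

**Step 3: the nonlinearity.** For $t<T$ let $\Sigma_t=\{|y|<r(t,x)\}$. Let $\mathcal O^\beta_t$ be the space of holomorphic functions on $\Sigma_t$ that are $C^\beta$ up to the boundary. We norm it by the $C^\beta$ norms on the two boundary curves.

We claim that $h\mapsto F(f^0+h)$ is a bounded holomorphic map from a ball about $0$ in $\mathcal O^{1+\alpha}_t$ to $\mathcal O^\alpha_t$, with radius and bound independent of $t$.

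Put $z_\pm=\zeta\pm i(f^0+h)$, so that $\mathbb B\pm i\mathbb A=z_\pm'C_{z_\pm}$. On $\Sigma_t$, difference quotients of $f^0$ have imaginary part $O(\sup r)$. Those of $h$ are $O(\|h'\|_\infty)$. So for small $T$ and small $h$, the maps $z_\pm$ are uniformly bi-Lipschitz on $\overline{\Sigma_t}$.

For $z=z_\pm$ we have $C_zz'=0$, and hence
$$C_zg(\zeta)=\frac1{2\pi}\oint\cot\frac{z(\zeta)-z(\eta)}2\Big(g(\eta)-g(\zeta)\frac{z'(\eta)}{z'(\zeta)}\Big)d\eta .$$
The integrand is holomorphic in $(\zeta,\eta)\in\Sigma_t^2$, so this formula extends $C_zg$ to $\Sigma_t$. Moving the contour to either boundary curve identifies the boundary value there with a singular Cauchy integral over a uniformly $C^{1+\alpha}$ curve. By Privalov's theorem, $C_z$ is uniformly bounded on $\mathcal O^\alpha_t$. Being bounded and pointwise holomorphic in $h$, it is holomorphic in $h$ in operator norm.

At $h=0$, the operator $\mathbb A$ has an analytic kernel in a fixed strip. The identity
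$$(1+A\mathbb A)^{-1}=1-A\mathbb A(1+A\mathbb A)^{-1}$$
therefore bounds the inverse uniformly on $\mathcal O^\alpha_t$. A Neumann series handles small $h$. This proves the claim. The same argument applies to $\omega$ and to $\mathcal L(f)F(f)$.

Put $Q(h)=F(f^0+h)-F(f^0)-dF(f^0)h$. By Cauchy's estimates, on a smaller ball,
$$\|Q(h_1)-Q(h_2)\|_{\mathcal O_t^\alpha}\le C\big(\|h_1\|+\|h_2\|\big)\|h_1-h_2\|, \tag{15}$$
with $\mathcal O_t^{1+\alpha}$ norms on the right.

**Step 4: the fixed point.** Let $\Pi_+$ be the projection onto positive Fourier modes. Let $\Pi$ be the projection onto negative modes plus half the mean. Put $u^*(\zeta)=\overline{u(\bar\zeta)}$. We solve
$$u_t=(cu)'+\mathcal Ru+\Pi Q(u+u^*),\qquad u_T=\nu\big(1-e^{-i(\zeta-x_T)}\big)^{1+\alpha}, \tag{16}$$
where
$$\mathcal Ru=\big(2i\partial_x\Pi_+(au)\big)^*+K(\operatorname{Re}u|_{\mathbb T}).$$
Since $\Lambda=i\partial_x-2i\partial_x\Pi_+$, taking real parts on $\mathbb T$ and using (5) shows that $f=f^0+2\operatorname{Re}u$ then solves (1).

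The terms of (16) have the following properties.

- The branch cut of $u_T$ is the ray $x_T+i[0,\infty)$, which misses $\mathcal D_T$. So $\|u_T\|_{1+\alpha,T}\le C\nu$.
- For $n>0$, the $n$-th Fourier coefficient of $au$ is $O(e^{-3n\rho/4}\sup_{\mathcal D_t}|u|)$. Since $r\le\rho/4$, we get $\|\mathcal Ru\|_{1+\alpha,t}\le C\sup_{\mathcal D_t}|u|$.
- We have $\|u+u^*\|_{\mathcal O_t^{1+\alpha}}\le C\|u\|_{1+\alpha,t}$.
- For $g\in\mathcal O^\alpha_t$, the function $\Pi g$ is the periodic Cauchy integral of $g$ over $\{y=r\}$. So $\|\Pi g\|_{\alpha,t}\le C\|g\|_{\mathcal O^\alpha_t}$.

Work in the Banach space of functions that are continuous for $t<T$ and $\zeta\in\mathcal D_t$, holomorphic in $\zeta$, and have finite norm $\sup_t\|u(t)\|_{1+\alpha,t}$. By (14) with $g_2=\mathcal Ru$, a Volterra series solves $u_t=(cu)'+\mathcal Ru+g_1$, with a bound by the first two terms of (14). By (15), problem (16) is then a contraction on a ball of radius $C\nu$ for small $\nu$.

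Since $r>0$ for $t<T$, Lemma 5 shows that $f$ is jointly analytic. The convergence statement follows from Step 3, the identity $\sigma_t=A\partial_x\mathcal L(f)F(f)$, and Cauchy's estimates where $r$ is bounded below. ∎

Uniqueness after the loss of parabolicity follows from logarithmic convexity, a method of Agmon and Nirenberg.

**Lemma 10.** Let $f,\tilde f$ be smooth periodic solutions that agree at time $t_1$. Suppose that at this time $\sigma_t-b\sigma_x<0$ at every zero of $\sigma$. Then $f=\tilde f$ for a short time afterwards.

*Proof.* The difference $h=\tilde f-f$ solves $h_t=-\Lambda(ah)+(bh)'+Kh$, where now $a,b,K$ are the coefficients in (5) averaged along the segment from $f$ to $\tilde f$. At $t_1$ we have $h=h_t=0$, so $a_t-ba_x<0$ at the zeros of $a$. On a short time interval, a cutoff near these zeros gives smooth real functions $w,e$ with
$$-(a_t-ba_x)=w^2+ea .$$

Write $h_t=Mh+Bh+Rh$. Here $M=-\frac12(\Lambda a+a\Lambda)$ is symmetric, $B=b\partial_x+\frac12b_x$ is skew, and $R$ is bounded on $L^2$. The first-order operator $M_t+[M,B]$ has principal symbol $-(a_t-ba_x+b_xa)|\xi|$. So, up to a bounded operator, it equals $w\Lambda w+(b_x-e)M$.

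Where $h\ne0$, put $\psi=h/\|h\|$ and $m=\langle M\psi,\psi\rangle$. Then $(\log\|h\|)'=m+O(1)$, and
$$m'=\langle(M_t+[M,B])\psi,\psi\rangle+2\|(M-m)\psi\|^2+2\langle(M-m)\psi,R\psi\rangle\ge-C(1+|m|).$$
The inequality uses $w\Lambda w\ge0$ and $\|M\psi\|\le\|(M-m)\psi\|+|m|$.

Suppose $h(t_2)\ne0$. Going backward from $t_2$ to the last zero of $h$, Gronwall's inequality bounds $m$ from above. So $\log\|h\|$ stays bounded below, a contradiction. ∎

**Proof of Theorem 2.** Apply Proposition 9 to the periodic solution constructed for Theorem 1. For small $T$ and then small $\nu$, we have $\sigma[f(-T/8)]>0$. All zeros of $\sigma[f]$ stay away from $(T,x_T)$ and lie close to the zero set of $\sigma^0(0,\cdot)$. Hence $\sigma_t-b\sigma_x<0$ at each of them. By Lemma 10, $f$ is the only smooth solution with datum $f(-T/8)$.

Near $x_T$, the last term of (12) equals
$$2\nu\cos\frac{\pi(1+\alpha)}2\,|x-x_T|^{1+\alpha}(1+o(1)).$$
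It belongs to no $C^{1+\beta}$ with $\beta>\alpha$. By lower semicontinuity, these norms of $f(t)$ tend to infinity. Shifting time by $T/8$ completes the proof. ∎

## 6. Small data

### Proof of Theorem 3(a)

The potential formulation holds in every dimension. Normalize gravity and permeability to $1$, and let $\mathbf v$ and $\mathsf p$ be the velocity and pressure. Put $c=(\rho_--\rho_+)/(\mu_--\mu_+)$. Darcy's law gives $e_y+\mathbf v/c=\kappa\nabla P$ with $P$ continuous, and
$$\operatorname{div}(\kappa\nabla P)=0,\qquad \partial_n\mathsf p_+-\partial_n\mathsf p_-=(\rho_--\rho_+)V,\qquad V=\kappa\partial_nP .$$
For compactly supported or periodic $f$, the function $P$ differs from the flat solution by a function of finite energy. Let $W$ be the tangential gradient of $P$. We call $(W,V)$ the *state* at a point of the interface. We must produce a state with $V<0$.

**A bump on a plane.** Let $g\in C_c^\infty(\mathbb R^N)$ with $g(0)=0$. For the interface $y=\varepsilon g(x)$, take the solution that differs by finite energy from the flat solution $P_0=W\cdot x+Vy/\kappa$. Denote its state at $0$ by $\mathcal M_\varepsilon[g](W,V)$. This is linear in $(W,V)$, and pulling back to the plane shows that it is smooth in $\varepsilon$.

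The first variation $\phi$ of $P$ is harmonic in the two half-spaces, with jumps
$$[\phi]=\frac{2AVg}{1-A^2},\qquad [\kappa\partial_y\phi]=2A\,W\cdot\nabla g .$$
With $\Lambda=|\nabla|$, its traces are therefore
$$\phi_\pm=-A\Lambda^{-1}(W\cdot\nabla g)\pm\frac{AVg}{1\pm A}.$$
The variation of the state is $\delta W=\nabla(\phi_++Vg/(1+A))$ and $\delta V=(1+A)(-\Lambda\phi_+-W\cdot\nabla g)$. That is, evaluating at $0$,
$$\delta W=V\nabla g-A\nabla\Lambda^{-1}(W\cdot\nabla g),\qquad \delta V=-(1-A^2)W\cdot\nabla g-AV\Lambda g . \tag{17}$$

**Inserting a small bump.** Suppose an interface is flat near $0$, with state $(W,V)$ there. In Cartesian coordinates adapted to the flat piece, replace it near $0$ by $y=\delta\varepsilon g(x/\delta)$. We claim that the new state at $0$ tends to $\mathcal M_\varepsilon[g](W,V)$ as $\delta\to0$.

The coefficient $\kappa$ changes on a set of measure $O(\delta^{N+1})$. So the new potential satisfies $\|\nabla(P_\delta-P)\|_2^2\le C\delta^{N+1}$, and $\delta^{-1}(P_\delta-P)(\delta\,\cdot)$ has bounded energy. Also $\delta^{-1}(P(\delta\,\cdot)-P(0))\to P_0$. By uniqueness, the rescaled $P_\delta$ converge, modulo constants, to the solution defining $\mathcal M_\varepsilon[g]$. Local regularity gives convergence of the states, which proves the claim.

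**The construction.** Let $g_0\in C_c^\infty$ equal $x_1$ near $0$. Let $g_1\le0$ be radial, smooth, nonzero and supported in an annulus. Then $\ell:=A\Lambda g_1(0)>0$. Fix a small $\eta>0$.

1. Start with the graph of $\eta g_0$. It is flat near $0$, and by (17) its state there has $W\ne0$.

2. Insert $n$ copies of $g_1$, each with $\varepsilon=L/n$, at rapidly decreasing scales. The interface stays flat near $0$. By (17) and radial symmetry,
$$\mathcal M_{L/n}[g_1]^n(W,V)\to(e^{L\ell/N}W,\,e^{-L\ell}V)\qquad(n\to\infty).$$
Choosing $L$ large, then $n$ large, and then the scales, we make $|V|\le\eta^2|W|$ with $W\ne0$.

3. Insert a last copy of $g_0$ with $\varepsilon=\eta$, rotated so that $\nabla g_0(0)=W/|W|$. By (17), the new normal flux is
$$-\eta(1-A^2)|W|+O(\eta^2)|W|<0 .$$

It remains to estimate the norms. In the original coordinates, the bumps of step 2 have the form $\delta_j\tilde g(x/\delta_j)$ with $\|\tilde g\|_{C^m}\le C_mL/n$. Their supports are disjoint, and $\delta_{j+1}\le\delta_j/2$. So the $W^{1,\infty}$ norm of the final graph is $O(\eta+L/n)$.

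The $k$-th Littlewood–Paley piece of the $j$-th bump has $L^p$ norm at most
$$C\,\frac Ln\,2^{-k(1+N/p)}\min\big(2^k\delta_j,\,(2^k\delta_j)^{-1}\big).$$
So the $B^{1+N/p}_{p,q}$ norm of the graph is $O(\eta+Ln^{1/q-1})$. Since $q>1$, both norms are $O(\eta)$ for large $n$. The periodic construction is identical. ∎

### Proof of Theorem 3(b) and (c)

The next lemma is a form of local backward smoothing. For $A=0$, local analyticity was proved by Shi [Sh]. Our proof constructs the Schwarz function, a tool used for two-phase flows in [Cr].

**Lemma 11.** If $f\in C([0,T];H^3(\mathbb X))$ solves (1) and $\sigma(0,x_0)<0$, then $f(0)$ is real-analytic near $x_0$.

*Proof.* By (2) and Schauder estimates, $G_\pm$ and their first spatial derivatives are continuous up to the interface, jointly with $t$. Extend them locally across the interface with the same regularity. Consider the system in $\mathbb C^2$
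$$\dot\zeta_1=\frac{(1+A)\overline{G_-(t,\bar\zeta_2)}-i}A,\qquad \dot\zeta_2=\frac{(1-A)G_+(t,\zeta_1)+i}A .$$
Its right side is holomorphic when $\zeta_1\in\Omega_+(t)$ and $\bar\zeta_2\in\Omega_-(t)$.

At a point $(z,\bar z)$ with $z$ on the interface, (4) shows that the right side equals
$$(w,\bar w)+iV(\tau,\bar\tau),\qquad w=\frac{\tau((1-A^2)W+iV)-i}A .$$
The normal component of $w$ is $(V-\tau_1)/A$, which is the normal velocity of the interface. Near $(0,x_0)$ we have $V<0$. So, backward in time, $\zeta_1$ enters $\Omega_+$ and $\bar\zeta_2$ enters $\Omega_-$, both transversally.

For small $s\ge0$ and $x$ near $x_0$, start at $(z(s,x),\overline{z(s,x)})$ at time $s$ and flow back to time $0$. Call the endpoint $\Theta(s,x)$. The map $\Theta$ is $C^1$. The differential $\mathcal J$ of this flow is complex linear, since the trajectory stays in the region of holomorphy. For some real $\beta$,
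$$\partial_x\Theta=|z_x|\,\mathcal J(\tau,\bar\tau),\qquad \partial_s\Theta=(\beta-iV)\,\mathcal J(\tau,\bar\tau).$$

Since $V\ne0$, the component $\Theta_1$ is a diffeomorphism onto a one-sided neighbourhood of an arc of the initial interface. The two derivatives above are complex multiples of each other. Hence $\Theta_2=\mathcal S(\Theta_1)$ with $\mathcal S$ holomorphic, and $\mathcal S(z)=\bar z$ on the arc.

Let $\psi$ map a half-disc conformally onto a smaller one-sided neighbourhood, taking the diameter into the arc. On the diameter, $\psi+\mathcal S\circ\psi$ is real and $\psi-\mathcal S\circ\psi$ is imaginary. By reflection, $\psi$ extends holomorphically across the diameter. By Kellogg's theorem, $\psi'\ne0$ there. So the arc is analytic. ∎

For (b), take $f_0$ from (a), with $\sigma[f_0](0)<0$. Add a small multiple of a $C_c^\infty$ function so that the sum is not analytic at $0$. The strict inequality persists, and Lemma 11 excludes a solution.

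For (c), convolve the periodic $f_0$ from (a) with a narrow Gaussian, and apply Lemma 5 and Proposition 9. For small $T$ and then small $\nu$, the datum $f(-T/8)$ is as close as we like to the smoothed $f_0$ in $C^3$. By (12), the curvature blows up after time $9T/8$. ∎
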